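\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\dist}{dist}

\title[Gauge rays and shortest disjoint paths]{Gauge rays on planar directed networks and shortest disjoint paths in quasi-polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Schrijver proved that, for fixed $k$, one can decide in polynomial time whether a planar digraph contains $k$ vertex-disjoint directed paths joining prescribed pairs of terminals. The complexity of minimizing the total length of the paths has remained open, even for $k=2$.

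In this paper we solve the minimization problem deterministically in time $N^{O(\log N)}$ on planar digraphs of size $N$, for every fixed $k$ and every position of the terminals. Hence the problem is not NP-hard unless all of NP has quasi-polynomial algorithms. Polynomially bounded integer lengths are treated exactly, and arbitrary non-negative lengths up to a factor $1+\varepsilon$. We do not reach polynomial time.

Like Abenda and Grinevich, we record along each walk its intersections with a gauge ray. This gives a polynomial family of edge sets, called barriers, with the following properties:

1) It is computed without knowing the optimal solution;

2) Two neighboring portions of the optimal solution are either separated by a barrier or joined by short directed paths in both directions;

3) The optimal solution has a recursive decomposition in which every part is cut out by $O(\log N)$ barriers.
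\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The disjoint paths problem asks for $k$ vertex-disjoint paths joining given pairs $(s_i,t_i)$. For fixed $k$ it is polynomial in undirected graphs \cite{RS}, whereas in digraphs it is NP-complete already for $k=2$ \cite{FHW}. Planarity restores tractability: Schrijver \cite{Sch} solved the problem in planar digraphs in time $N^{O(k)}$, and Cygan, Marx, Pilipczuk and Pilipczuk \cite{CMPP} showed that it is fixed-parameter tractable there.

Much less is known about the \emph{min-sum} problem, where the total length of the paths must be minimal. For undirected graphs there are polynomial algorithms for $k=2$ (randomized, \cite{BH}), for grids \cite{MMPS}, and for planar graphs with special arrangements of the terminals on one or two faces \cite{KS,BNZ,DIKM,CD}. For planar digraphs, Colin de Verdi\`ere and Schrijver \cite{CS} solved the case in which all sources lie on one face and all sinks on another. The directed planar problem is listed as open in \cite{KS,BNZ}, even for two paths. For arbitrary terminals we know of no earlier bound better than the time $2^{O(\sqrt N\log N)}$ given by planar separators, and of no earlier result that excludes NP-hardness.

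The variant in which every single path must be a shortest path is better understood. It is polynomial for fixed $k$ in planar digraphs \cite{BK} and, by very recent work, in all digraphs \cite{Am,CQW,LRS}; see also \cite{PSW}. That variant decides whether the min-sum optimum equals the sum of the $k$ distances. It gives no information on the optimum once the paths are forced to make detours.

\smallskip

In this paper we prove the following statement.

\begin{theorem}\label{thm:main}\textbf{Shortest disjoint paths in planar digraphs.}
There are a function $C(k)=2^{O(k^2)}$ and a deterministic algorithm with the following property. Given a planar digraph with $N$ vertices and arcs in total, and $k$ pairs $(s_i,t_i)$, the algorithm finds vertex-disjoint directed $s_i$--$t_i$ paths with the minimum total number of arcs, or reports that no such paths exist, in time $N^{C(k)\log N}$.
\end{theorem}

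One step of our proof uses gauge rays, a notion from the construction of edge vectors by Abenda and Grinevich \cite{AG}. They extend the boundary measurement of Postnikov \cite{Pos} to walks that start inside a planar directed network. For such walks the relevant topological information cannot be read on the boundary, and they recover it by counting intersections with gauge rays. The count is additive along a walk, so it can be built into relations at the vertices.

We meet a similar difficulty. To separate a portion $\sigma$ of the unknown optimum from its neighbor on the left, we would like to grow a ball around $\sigma$ on its left side only. An ordinary ball also spreads to the right, crosses other paths, and may come back to the neighbor from behind. The intersection number with a gauge ray tells these two kinds of walks apart, and it can be computed without knowing $\sigma$. In contrast with \cite{AG}, we keep this number as an integer rather than as a sign, and we minimize over walks rather than sum over them. Their local winding index is not needed.

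The other ingredients have well-known ancestors. We use the irrelevant vertex theorem of \cite{CMPP}, and rerouting inside a large grid goes back to \cite{RS,AKK}. Dynamic programming over separators taken from a small precomputed family appears in \cite{AW,MP}. Irrelevant vertex arguments ignore lengths, which is the usual obstacle to using them in optimization problems \cite{PSW}. We avoid it by arranging that every new piece of path is paid for by a longer discarded piece.

\smallskip

Two natural problems remain open. The first is whether the running time can be made polynomial; the logarithm enters only through the doubling argument in Proposition \ref{prop:short}. The second is the exact solution for lengths written in binary.

\smallskip

\paragraph{\textbf{Main results and plan of the paper}}
In Section \ref{sec:net} we describe the complement of an optimal solution. In Section \ref{sec:bar} we introduce the barriers and prove the alternative between a barrier and a pair of short jumps (Theorem \ref{thm:alt}). Places where jumps can be paid for are called gates. In Section \ref{sec:gate} we show that the gates form a graph of bounded treewidth (Theorem \ref{thm:tw}); the routing lemma needed there is proven in Appendix \ref{app}. In Section \ref{sec:alg} we prove Theorem \ref{thm:main} and extend it to weighted networks (Corollary \ref{cor:weights}).

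\section{Planar directed networks and optimal linkages}\label{sec:net}

We use the following notations throughout the paper:
\begin{enumerate}
\item $G$ is a digraph without loops embedded in the sphere, and an \emph{edge} is an arc whose direction is ignored;
\item $\delta(X)$ is the set of edges with exactly one end in the vertex set $X$;
\item The sum of two sets is their symmetric difference, so that $\delta(X+Y)=\delta(X)+\delta(Y)$;
\item Logarithms are to base $2$.
\end{enumerate}

\begin{definition}\textbf{Linkages.}
A linkage is a family of vertex-disjoint directed paths, possibly of length zero. Its demand is the set of pairs (first vertex, last vertex) of its paths. Its length is its number of arcs.
\end{definition}

Connected components are treated separately, so we assume that $G$ is connected. After attaching a pendant arc to each terminal, we may also assume that the $2k$ terminals are distinct and have degree one.

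To break ties, we give the $j$-th arc the weight $1+2^{-j}$ and call a linkage \emph{better} than another one if it has smaller weight. A shorter linkage is always better, and distinct linkages with the same demand have distinct weights. If the instance has a solution, $P=P_1\cup\dots\cup P_k$ denotes the best one. It is used only in the analysis.

We need two published results.

\begin{theorem}\label{thm:irr}\textbf{Irrelevant vertex \cite{CMPP}.}
There is $d(k)=2^{O(k^2)}$ with the following property. Consider $k$ terminal pairs in a plane digraph, and $d(k)$ disjoint concentric directed cycles of alternating orientations, such that the outermost cycle encloses no terminal. Let $v$ be a vertex of the innermost cycle. If the pairs are joined by a linkage, then they are joined by a linkage avoiding $v$.
\end{theorem}

\begin{theorem}\label{thm:grid}\textbf{Planar grid theorem \cite{RST}.}
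A planar graph without a $g\times g$ grid minor has treewidth $O(g)$.
\end{theorem}

\subsection{The medial graph of the optimal linkage}

Fix a spanning tree $T$ of the underlying graph of $G$, rooted at $s_1$ and chosen independently of $P$. For a vertex $v$, let $\pi(v)$ be the first vertex of $P$ on the path of $T$ from $v$ to the root. Let $F$ consist of the edges joining each vertex outside $P$ to its parent. Then $H=P\cup F$ is a spanning forest with $k$ trees, each containing one of the paths $P_i$.

\begin{definition}\textbf{Rungs and the medial graph.}
The edges outside $H$ are called rungs. The medial graph $M$ is the subgraph of the dual of $G$ whose nodes are all the faces and whose edges are the duals of the rungs. We identify a rung with its dual. A node is marked if the corresponding face is incident to a terminal.
\end{definition}

By planar duality $M$ is connected and has $k$ faces. Walking around a face of $M$ is the same as making a \emph{tour} around a tree of $H$. Under $\pi$ such a tour runs along $P_i$ from $s_i$ to $t_i$ and back, and it reverses its direction only at marked nodes.

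\begin{definition}\textbf{Core, chains and pockets.}
The core of $M$ is obtained by repeatedly deleting unmarked nodes of degree one. The deleted edges form trees hanging from the core, called pockets. A node of the core is special if it is marked or has degree at least three in the core. The special nodes divide the core into paths, possibly closed, called chains.

A sequence $\mu=(e_1,\dots,e_m)$ of consecutive edges of $M$ is a regular path if it is part of a chain, or if it lies in a pocket and is directed towards the core.
\end{definition}

The core has cycle rank $k-1$ and at most $2k$ leaves. Therefore there are $O(k)$ special nodes and $O(k)$ chains.

For a regular path $\mu$, let $u_j$ and $u'_j$ be the left and right ends of $e_j$, and set $x_j=\pi(u_j)$, $x'_j=\pi(u'_j)$. We write $\mu[i,j]=(e_i,\dots,e_j)$.

\begin{lemma}\label{lem:cell}\textbf{The cell of a regular path.}
Let $\mu$ be a regular path with $m\ge2$.
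\begin{enumerate}
\item The vertices $x_1,\dots,x_m$ move monotonically along one path of $P$, and so do $x'_1,\dots,x'_m$.
\item Let $\lambda$ and $\lambda'$ be the paths of $H$ from $u_1$ to $u_m$ and from $u'_1$ to $u'_m$. Then $e_1,\lambda,e_m,\lambda'$ form the boundary walk of an open disc $\Delta(\mu)$. The vertices in $\Delta(\mu)$ lie outside $P$, in subtrees of $F$ hanging from $\lambda$ (the left part) or from $\lambda'$ (the right part). The edges in $\Delta(\mu)$ that pass from the left side of $\mu$ to its right side are exactly $e_2,\dots,e_{m-1}$.
\item If $\mu$ lies in a pocket, then $x_m,\dots,x_1,x'_1,\dots,x'_m$ appear in this order, or in the reverse order, on a single path of $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Follow the face of $M$ on the left of $\mu$ from $e_1$ to $e_m$. We visit only inner nodes of $\mu$ and trees of $M$ hanging from them, and none of these nodes is marked. So this \emph{left tour} never turns around a terminal. The same holds for the \emph{right tour}, which gives (1). In a pocket, the tour from one side of $e_m$ to its other side meets no marked node, which gives (3).

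The nodes just described span a tree in $M$. Gluing the corresponding faces along the rungs of this tree gives an open disc bounded by $e_1$, $e_m$ and the two tours. The left tour passes once along each edge of $\lambda$ and goes completely around some subtrees of $H$ hanging from $\lambda$. These subtrees contain no terminal, hence no arc of $P$. Adding them, and the analogous subtrees on the right, we obtain the open disc $\Delta(\mu)$. A rung of a tree hanging from $\mu$ has both ends on the same tour, which proves the last claim of (2).
\end{proof}

The subpaths $\sigma$ and $\sigma'$ of $P$ between $x_1,x_m$ and between $x'_1,x'_m$ are the \emph{sides} of $\mu$. We denote by $r(\mu)$ the length of the shorter side, and we abbreviate $r(i,j)=r(\mu[i,j])$. By Lemma \ref{lem:cell}(1),
\begin{equation}\label{eq:super}
r(i,l)\ge r(i,j)+r(j,l)\qquad(i\le j\le l).
\end{equation}

\begin{definition}\textbf{Jumps.}
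A jump across $\mu$ is a directed path in $G$ from a vertex of one side of $\mu$ to a vertex of the other side. We require that it uses only $e_1$, $e_m$ and edges in $\Delta(\mu)$, and that its inner vertices lie in $\Delta(\mu)$. If the two sides overlap, its ends may coincide.
\end{definition}

\section{Systems of barriers on planar networks}\label{sec:bar}

\subsection{Gauge rays and the lifted network}

For each ordered pair of faces $a,b$ fix a \emph{gauge ray}. This is a simple curve from $a$ to $b$ that avoids the vertices and crosses each edge at most once, transversally. If $a=b$, it stays inside the face. Let $\Int(e)\in\{-1,0,1\}$ be the signed intersection number of the arc $e$ with the ray.

\begin{definition}\textbf{The lifted network.}
The digraph $\widetilde G=\widetilde G_{ab}$ has the vertices $(v,z)$, where $v$ is a vertex of $G$ and $z$ is an integer with $|z|\le 2N$. For every arc $e=(u,v)$ it has the arcs from $(u,z)$ to $(v,z+\Int(e))$, whenever both vertices exist.
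\end{definition}

Puncture the sphere at the two ends of the ray. The infinite cyclic cover of the resulting annulus is a strip, and $\widetilde G$ is a finite part of the preimage of $G$ in it. This preimage does not change if a puncture moves inside its face.

The distances from a fixed vertex of $\widetilde G$ satisfy, at all other vertices, the relations
\[
E(v,z)=1+\min_{e=(u,v)}E\bigl(u,z-\Int(e)\bigr).
\]
They are the min-plus counterpart of the linear relations in \cite{AG}. An \emph{out-ball} consists of the vertices at directed distance at most $\rho$ from a given vertex. An \emph{in-ball} is defined in the same way with the arcs reversed.

\begin{definition}\label{def:barrier}\textbf{Barriers.}
Choose the following data:
\begin{enumerate}
\item Two faces $a,b$;
\item Vertex sets $A,A'$ of $\widetilde G_{ab}$, each the union of at most two lifts of paths of $T$;
\item A set $B$ which is empty, or is an out-ball or an in-ball of radius at most $N$ in $\widetilde G_{ab}-(A\cup A')$;
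\item A connected component $U$ of the underlying graph of $\widetilde G_{ab}-(A\cup B)$.
\end{enumerate}
The projection to $G$ of the edge set $\delta(U)$ is called a barrier. Every single edge of $G$ is also called a barrier.
\end{definition}

There are $N^{O(1)}$ barriers. They do not depend on $P$, and they can be listed in polynomial time.

\begin{definition}\textbf{Short edge sets.}
An edge set $C$ is $t$-short if $C+\delta(S)$ is a sum of at most $t$ barriers for some vertex set $S$ disjoint from $P$.
\end{definition}

The sum of a $t$-short set and a $t'$-short set is $(t+t')$-short. We regard a path of $M$ as a set of edges of $G$.

\subsection{The alternative between barriers and jumps}

\begin{theorem}\label{thm:alt}\textbf{Barrier or jumps.}
Let $\mu$ be a regular path. Either $\mu$ is $1$-short, or $r(\mu)>0$ and there are two jumps across $\mu$, in opposite directions, each of length at most $r(\mu)$.
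\end{theorem}

\begin{proof}
If $m=1$, then $\mu$ is a barrier. Let $m\ge2$ and assume, by symmetry, that $\sigma$ is the shorter side.

Let $a$ and $b$ be the end nodes of $\mu$; these faces lie outside $\Delta(\mu)$. Put a puncture in $a$ close to the corner at $u_1$ next to $e_1$, and a puncture in $b$ close to the corner at $u_m$ next to $e_m$. Prolong $\lambda$ through these two corners to a simple arc joining the punctures. Each lift of this arc cuts the strip into two halves.

Fix the lift $\widetilde\lambda$ of $\lambda$ starting at $(u_1,0)$. Let $\widetilde\Delta$ be the lift of the disc $\Delta(\mu)$ attached to it along the left tour, and call \emph{inner} the half of the strip containing $\widetilde\Delta$. The boundary of $\widetilde\Delta$ consists of lifts $\widetilde e_1,\widetilde\lambda,\widetilde e_m,\widetilde\lambda'$. Let $\mathcal E$ consist of $\widetilde e_1$, $\widetilde e_m$ and the edges in $\widetilde\Delta$. The closure of $\widetilde\Delta$ is connected and has at most $2N$ vertices, so it is contained in $\widetilde G$. We use two facts:
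\begin{itemize}
\item[(a)] Every edge leaving $\widetilde\lambda$ into the inner half belongs to $\mathcal E$.
\item[(b)] The path $\widetilde\lambda'$ is disjoint from $\widetilde\lambda$, and so lies in the inner half.
\end{itemize}
Fact (a) holds because the left tour sweeps all the corners on the inner side of $\widetilde\lambda$ between $\widetilde e_1$ and $\widetilde e_m$. For (b), at a common vertex the right tour would occupy one of these corners, whereas the two tours have no corner in common.

We now choose the data of Definition \ref{def:barrier}. If $r(\mu)=0$, then $\lambda$ lies in one component of $F$ and is a path of $T$. In this case let $A$ be the vertex set of $\widetilde\lambda$, and let $A'=B=\emptyset$.

If $r(\mu)>0$, then $\lambda$ consists of $\sigma$ and two paths of $T$, and similarly for $\lambda'$. Let $\widetilde\sigma\subset\widetilde\lambda$ and $\widetilde\sigma'\subset\widetilde\lambda'$ be the lifts of the sides. Let $A$ and $A'$ be the sets of the remaining vertices of $\widetilde\lambda$ and $\widetilde\lambda'$. Let $B$ be the out-ball of radius $r(\mu)$ in $\widetilde G-(A\cup A')$ centered at the first vertex of the directed path $\widetilde\sigma$. Then $B$ contains $\widetilde\sigma$. In both cases $A\cup B$ contains $\widetilde\lambda$.

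\emph{Case 1: $B$ meets $\widetilde\lambda'$.} Then there is a directed path of length at most $r(\mu)$ from $\widetilde\sigma$ to $\widetilde\sigma'$ avoiding $A\cup A'$. Take a minimal one, so that its inner vertices avoid $\widetilde\lambda\cup\widetilde\lambda'$. By (b) it leaves $\widetilde\lambda$ into the inner half, and by (a) it stays in $\widetilde\Delta$ until it reaches $\widetilde\sigma'$, unless it is one of the edges $\widetilde e_1,\widetilde e_m$. Its projection is a jump from $\sigma$ to $\sigma'$.

\emph{Case 2: $B$ misses $\widetilde\lambda'$.} Let $U$ be the component of $\widetilde G-(A\cup B)$ containing $\widetilde\lambda'$. It lies in the inner half. A vertex of $B$ in the inner half is reached from $\widetilde\lambda$ without meeting $\widetilde\lambda'$, so by (a) it lies in $\widetilde\Delta$. Hence every edge of $\delta(U)$ either has an end in $\widetilde\Delta$ or leaves $\widetilde\lambda$ into the inner half. Therefore $\delta(U)\subset\mathcal E$.

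Let $U_0$ consist of the vertices of $\widetilde\lambda'$ and of the right part of $\widetilde\Delta$. By Lemma \ref{lem:cell}(2), the edges of $\mathcal E$ with exactly one end in $U_0$ are the lifts $\widetilde e_1,\dots,\widetilde e_m$ of the edges of $\mu$. Both $U$ and $U_0$ contain $\widetilde\lambda'$ and avoid $\widetilde\lambda$. So, if $\widetilde S$ is the set of vertices of $\widetilde\Delta$ lying in $U+U_0$, then
\[
\{\widetilde e_1,\dots,\widetilde e_m\}+\delta(\widetilde S)=\delta(U).
\]
The projection is injective on $\widetilde\Delta$ and on $\mathcal E$, and $\Delta(\mu)$ contains no vertex of $P$. Thus $\mu$ is $1$-short.

If $r(\mu)=0$, we are in Case 2. Otherwise we repeat the argument with the in-ball centered at the last vertex of $\widetilde\sigma$. Either $\mu$ is $1$-short, or we also obtain a jump from $\sigma'$ to $\sigma$.
\end{proof}

\begin{remark}
The parity of the intersection number would not suffice. A walk that leaves $\sigma$ on the wrong side may wind any number of times around a puncture before it enters the cell through $\sigma'$.
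\end{remark}

\subsection{Gates}

\begin{definition}\label{def:gate}\textbf{Gates.}
A regular path $\mu=(e_1,\dots,e_m)$ is a gate if, for some $i<j$, there are two jumps across $\mu[i,j]$ in opposite directions, each of length smaller than both $r(1,i)$ and $r(j,m)$.
\end{definition}

Thus each side of a gate contains more arcs than such a jump, both before and after the end of the jump. A regular path containing a gate is a gate.

\begin{lemma}\label{lem:pocket}
A regular path in a pocket is not a gate.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:cell}(3), one of the two jumps of such a gate would go from a vertex $p$ of some path of $P$ to a later vertex $q$ of the same path. The subpath from $p$ to $q$ contains the subpath between $x_i$ and $x_1$, so it is longer than the jump. Replacing it by the jump would shorten $P$.
\end{proof}

\begin{proposition}\label{prop:short}\textbf{Paths without gates are short.}
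A regular path which is not a gate is $(2\log N+4)$-short.
\end{proposition}

\begin{proof}
Put $\alpha(j)=r(1,j)$ and $\beta(j)=r(j,m)$. Then $\alpha$ is non-decreasing and $\beta$ is non-increasing. By Theorem \ref{thm:alt} and Definition \ref{def:gate}, the path $\mu[i,j]$ is $1$-short whenever $r(i,j)=0$ or $r(i,j)<\min(\alpha(i),\beta(j))$.

Let $h$ be the last index with $\alpha(h)\le\beta(h)$. For $i\le j\le h$ the above minimum is $\alpha(i)$. We split $\{1,\dots,h\}$ into intervals: starting from $i$, take the largest $j\le h$ with $r(i,j)<\max(\alpha(i),1)$, and continue from $j+1$. Each interval gives a $1$-short path. If $j<h$, then \eqref{eq:super} gives
\[
\alpha(j+1)\ge\alpha(i)+\max(\alpha(i),1).
\]
Since $\alpha\le N$, there are at most $\log N+2$ intervals. The indices larger than $h$ are treated symmetrically, starting from $m$ and using $\beta$.
\end{proof}

\section{Rerouting and the treewidth of the gate graph}\label{sec:gate}

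In each chain $(e_1,\dots,e_m)$ we \emph{select} some rungs. First we select $e_1$. After selecting $e_i$, we select the first $e_j$ such that $(e_i,\dots,e_j)$ is a gate, as long as there is one. Finally we select $e_m$. The part of a chain strictly between two consecutive selected rungs is never a gate.

\begin{definition}\textbf{The gate graph.}
The plane multigraph $\Gamma$ is obtained from the union of $H$ and the selected rungs by contracting $F$. Its vertices are those of $P$, and its edges are the arcs of $P$ and the selected rungs.
\end{definition}

Every cycle of $M$ contains a whole chain. So deleting the selected rungs from $M$ leaves a forest, and the trees of this forest correspond to the faces of $\Gamma$.

We call a face \emph{regular} if it lies between two consecutive selected rungs that delimit a gate. It is a quadrilateral bounded by these rungs and by the two sides of the gate, which have positive length. Jumps in distinct regular faces have no common inner vertex. The other faces are \emph{exceptional}. There is one for each special node and at most one more for each chain.

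So there are $O(k)$ exceptional faces, with $O(k)$ rungs on their boundaries in total. A corner between two rungs belongs to an exceptional face. Hence $\Gamma$ has maximum degree $O(k)$.

\begin{theorem}\label{thm:tw}\textbf{Bounded treewidth.}
The gate graph has treewidth $2^{O(k^2)}$.
\end{theorem}

We first extract a rectangular pattern from a graph of large treewidth. Set
\[
D=2d(k),\qquad W=2D^2,\qquad R=(2D+4)W+D+2.
\]

\begin{lemma}\label{lem:rect}\textbf{A rectangle of gates.}
If the treewidth of $\Gamma$ exceeds a suitable constant times $kR$, then the sphere contains an embedded closed rectangle with the following properties:
\begin{enumerate}
\item It contains no terminal, and it meets $P$ exactly in $D$ disjoint horizontal segments $\tau_1,\dots,\tau_D$, called lanes, running from its left side to its right side;
\item Vertical segments divide it into $W$ columns. In each column and between any two consecutive lanes there is a regular face, whose two sides lie on these lanes and whose closure avoids the vertical segments.
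\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem \ref{thm:grid}, $\Gamma$ has a large grid minor. Taking disjoint subgrids, we find more disjoint discs than there are exceptional faces, each bounded by the outermost of $R+1$ disjoint nested cycles. One of these open discs, say $\Delta_0$, contains only regular faces. In particular it contains no terminal. Let $z_0$ be a vertex of its innermost cycle.

For distinct points $z,z'$, let $\dist(z,z')$ be the least number of closed faces of $\Gamma$ whose union is connected and contains both points. A face cannot cross any of the nested cycles. Therefore all points with $\dist(z_0,z)<R$ lie in $\Delta_0$.

Parametrize each regular face by a square, with horizontal sides on $P$ and vertical sides on the rungs. At a vertex in $\Delta_0$ at most one rung ends on each side of $P$, so the squares fit together like bricks. Their horizontal and vertical segments form two transverse topological foliations of $\Delta_0$ without singularities. The components of $P\cap\Delta_0$ are horizontal leaves. Since $\Delta_0$ is an open disc, no leaf is closed, and a vertical leaf meets a horizontal leaf at most once. This is the classical Poincar\'e--Bendixson property of foliations of the plane, see \cite{HR}.

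Follow $P$ from $z_0$. The path eventually leaves $\Delta_0$, and $\dist(z_0,\cdot)$ changes by at most one along each arc. For $t=1,\dots,W$, let $z_t$ be the first vertex with $\dist(z_0,z_t)=(2D+4)t$. Let $\tau_1$ be the subpath from $z_0$ to $z_W$.

From each point of $\tau_1$ follow the vertical leaf, always on the same side, until it has met $P$ another $D-1$ times. These segments stay in $\Delta_0$ and depend continuously on the starting point. They are pairwise disjoint, since no vertical leaf meets $\tau_1$ twice. So they sweep an embedded rectangle satisfying (1).

Use the vertical segments through $z_0,\dots,z_W$ to define the columns. Suppose that in the $t$-th column every face between $\tau_j$ and $\tau_{j+1}$ touches one of the two bounding segments. Then at most two closed faces connect these segments, and $\dist(z_{t-1},z_t)\le 2(D-1)+2$. This contradicts the triangle inequality, and (2) follows.
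\end{proof}

Each lane is directed either to the left or to the right. We call its first point an \emph{entry} and its last point an \emph{exit}. A \emph{pairing} matches some of the entries with distinct exits. It is \emph{non-crossing} if its pairs can be joined by disjoint curves in the rectangle.

\begin{proof}[Proof of Theorem \ref{thm:tw}]
Since $kR=2^{O(k^2)}$, it is enough to show that the rectangle of Lemma \ref{lem:rect} cannot exist. Suppose that it does.

Build an auxiliary plane digraph as follows. Outside the rectangle keep only $P$. Inside it put a $D\times D$ grid with both arcs on every edge, and identify the ends of its $j$-th row with the ends of $\tau_j$. Following the rows, we see that this digraph has a linkage joining the terminals. The grid contains $d(k)$ concentric cycles, which we orient alternately. By Theorem \ref{thm:irr} there is a linkage $P'$ joining the terminals and avoiding some vertex $v$ of the grid.

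The parts of $P'$ inside the grid define a non-crossing pairing. We claim that one of its pairs involves two different lanes. Otherwise $P'$, read from the sources, would follow $P$ outside the rectangle and would cross the rectangle $D$ times. These $D$ disjoint crossings would use all the $D$ vertices of the grid column containing $v$, which is impossible.

By Lemma \ref{lem:route}, the same pairing is realized by disjoint directed paths made of lanes and of jumps from the gates in Lemma \ref{lem:rect}(2). Together with the parts of $P'$ outside the rectangle, they form a linkage $P''$ in $G$ joining the terminals. It uses at least one jump, and all its other arcs belong to $P$.

Consider a jump of $P''$, and the lane that it leaves. By Lemma \ref{lem:route}, the rest of this lane in the same column is not used by $P''$. By Definition \ref{def:gate}, this unused part has more arcs than the jump. Distinct jumps lie in distinct columns, so the unused parts are disjoint. Hence $P''$ is shorter than $P$, a contradiction.
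\end{proof}

\section{The algorithm and its extension to weighted networks}\label{sec:alg}

\subsection{A recursive decomposition by barriers}

Let $\mathcal X_t$ be the family of vertex sets $X$ such that $\delta(X)$ is a sum of at most $t$ barriers. Since $G$ is connected, $\delta(X)$ determines $X$ up to complementation. Hence $\mathcal X_t$ has $N^{O(t)}$ members and can be listed in time $N^{O(t)}$.

\begin{proposition}\label{prop:sep}\textbf{Small cuts of the gate graph are cut out by barriers.}
Let $L$ be a set of vertices of $P$ such that at most $c$ edges of $\Gamma$ leave $L$. Put $t=c(6\log N+13)$. Then there is $X\in\mathcal X_t$ with $X\cap V(P)=L$.
\end{proposition}

\begin{proof}
Let $X_0=\pi^{-1}(L)$. The cut $\delta(X_0)$ contains no edge of $F$. It consists of at most $c$ edges of $\Gamma$ and of a set $C$ of unselected rungs.

A cut has even degree at every node of the dual graph. So $C$ is a subforest of $M$ with at most $2c$ nodes of odd degree, and it is an edge-disjoint union of at most $c$ paths.

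Each of these paths avoids the selected rungs, and in particular the first and last edges of all chains. It is therefore the union of at most two regular paths in pockets and at most one part of a chain lying strictly between consecutive selected rungs. None of these is a gate, by Lemma \ref{lem:pocket} and by the rule of selection. By Proposition \ref{prop:short}, the set $\delta(X_0)$ is $t$-short.

Thus there is a set $S$ disjoint from $P$ such that $\delta(X_0+S)=\delta(X_0)+\delta(S)$ is a sum of at most $t$ barriers. Take $X=X_0+S$.
\end{proof}

\begin{lemma}\label{lem:tree}\textbf{The decomposition tree.}
There is $c=c(k)=2^{O(k^2)}$ and a rooted binary tree whose leaves are the vertices of $P$, with the following property. For every node, at most $c$ edges of $\Gamma$ leave the set $L$ of leaves below it.
\end{lemma}

\begin{proof}
Take a tree decomposition of $\Gamma$ given by Theorem \ref{thm:tw}. Attach each vertex of $\Gamma$ as a leaf to one bag containing it. Make the tree binary by duplicating bags, and discard the superfluous nodes. An edge leaving $L$ has an end in the bag of the corresponding node, or in the leaf itself. It remains to recall that $\Gamma$ has maximum degree $O(k)$.
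\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $c$ be as in Lemma \ref{lem:tree}, and $t$ as in Proposition \ref{prop:sep}. The algorithm keeps a table with one entry for each pair $(X,\mathcal D)$, where $X\in\mathcal X_t$ and $\mathcal D$ is a demand with at most $c+k$ pairs. An entry is empty or holds a linkage with demand $\mathcal D$ and with all its vertices in $X$. To \emph{offer} a linkage means to write it into every entry for which it is admissible and which is empty or holds a worse linkage.

First the algorithm offers all one-vertex linkages. Then it performs $N$ rounds. In each round it considers every two disjoint linkages stored at the beginning of the round, together with every set of at most $c$ arcs. If their union is a linkage, it offers this union. Finally it returns the entry for $X=V(G)$ and the given demand, or reports failure if this entry is empty.

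The table has $N^{O(c\log N)}$ entries, and the running time is polynomial in this number. Every stored linkage is a linkage of $G$, so the answer is correct when there is no solution.

Suppose that $P$ exists. For a node of the decomposition tree with leaf set $L$, let $P[L]$ be the linkage induced by $P$ on $L$. It has at most $c+k$ paths. Let $X_L$ be given by Proposition \ref{prop:sep}, with $X_L=V(G)$ at the root. Since $X_L\cap V(P)=L$, any linkage in $X_L$ with the same demand as $P[L]$ can replace $P[L]$ in $P$. Therefore $P[L]$ is the best linkage admissible for this entry. Once offered, it stays in the table.

For a leaf, $P[L]$ is offered at the start. For a node with children $L_1,L_2$, it is the union of $P[L_1]$, $P[L_2]$ and at most $c$ arcs. By induction, $P[L]$ is stored after as many rounds as the height of its node. Hence the algorithm returns $P$.
\end{proof}

\subsection{Weighted networks and hardness}

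\begin{corollary}\label{cor:weights}
Fix $k$, and consider the min-sum problem for $k$ paths in planar digraphs of size $N$.
\begin{enumerate}
\item With integer lengths in $[0,\Lambda]$, $\Lambda\ge1$, it is solvable exactly in time $(N\Lambda)^{O(\log(N\Lambda))}$.
\item With non-negative rational lengths and $0<\varepsilon\le1$, a solution of length at most $1+\varepsilon$ times the optimum can be found in time $(N/\varepsilon)^{O(\log(N/\varepsilon))}$ times a polynomial in the input size.
\item With polynomially bounded integer lengths, it is not NP-hard unless $\mathrm{NP}\subset\mathrm{DTIME}(n^{O(\log n)})$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), replace an arc of length $\ell$ by a directed path of $N\ell+1$ arcs. A linkage of the original digraph has fewer than $N$ arcs, so an optimum of the new instance is an optimum of the old one. Statement (3) follows from (1).

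For (2), try every possible value $\ell_0$ of the largest arc length in an optimal solution, and delete all longer arcs. If $\ell_0=0$, any solution in the remaining digraph is optimal. Otherwise replace each length $\ell$ by $\lfloor N\ell/(\varepsilon\ell_0)\rfloor$ and apply (1). For the correct $\ell_0$ the rounding costs at most $\varepsilon\ell_0$, which is at most $\varepsilon$ times the optimum.
\end{proof}

\appendix

\section{Realization of non-crossing pairings by jumps}\label{app}

In this Appendix we complete the proof of Theorem \ref{thm:tw}. We use the rectangle of Lemma \ref{lem:rect}, with $D$ lanes and $W=2D^2$ columns. In every column, any two consecutive lanes are joined by a jump in each direction. Jumps in distinct columns are disjoint, and their inner vertices avoid $P$.

\begin{lemma}\label{lem:route}\textbf{Routing in the rectangle.}
Every non-crossing pairing is realized by disjoint directed paths made of lanes and jumps, with at most one jump in each column. Moreover, when a path leaves a lane by a jump, no path uses the rest of that lane in the same column.
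\end{lemma}

\begin{proof}
Group the columns into $D$ blocks of $2D$ consecutive columns. Number the columns of a block $-D,\dots,-1,1,\dots,D$ from left to right.

We first describe a \emph{transfer} from lane $i$ to lane $j\ne i$ inside one block. The path enters the block along lane $i$ and moves towards lane $j$, one lane at a time. It makes its $s$-th jump in column $s$ if its current lane is directed to the right, and in column $-s$ otherwise. This column lies ahead of the path, because the previous jump was made in column $\pm(s-1)$. After the last jump the path follows lane $j$ out of the block.

A transfer uses distinct columns for its jumps. It uses one segment of each lane from $i$ to $j$, and no other lane. We shall perform at most one transfer in each block, and only when no other path occupies a lane from $i$ to $j$ in that block. All other paths present in the block pass straight through. This guarantees disjointness and the last assertion of the Lemma.

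Consider the pairs with both ends on the left side of the rectangle. Since the pairing is non-crossing, every matched end between the two ends of such a pair belongs to another such pair, nested inside it. We realize these pairs by transfers in the leftmost blocks, taking inner pairs first. The lanes required by each transfer are then free. The pairs with both ends on the right side are treated symmetrically in the rightmost blocks.

The remaining pairs cross the rectangle. Let their left ends be on lanes $i_1<\dots<i_p$ and their right ends on lanes $j_1<\dots<j_p$. The $s$-th pair joins lanes $i_s$ and $j_s$, and these two lanes have the same direction. Reading the middle blocks from left to right, we move the $s$-th path from lane $i_s$ to lane $j_s$ by one transfer. For a path directed to the left, this is the transfer from $j_s$ to $i_s$.

First we move the paths with $j_s<i_s$, in increasing order of $s$. At that moment the two neighboring paths occupy lanes $\min(i_{s-1},j_{s-1})<j_s$ and $i_{s+1}>i_s$. Then we move the paths with $j_s>i_s$, in decreasing order of $s$. Now the neighbors occupy lanes $\min(i_{s-1},j_{s-1})<i_s$ and $j_{s+1}>j_s$. In both cases the required lanes are free.

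There are at most $D$ pairs and each needs at most one transfer, so $D$ blocks suffice.
\end{proof}

\end{document}
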